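\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Constraint maps: the free boundary up to codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundary of energy-minimizing constraint maps from $\R^n$ to the exterior of a uniformly convex obstacle. When the obstacle is real analytic, for instance a ball, we prove that the free boundary is a real-analytic hypersurface outside a closed set of dimension at most $n-2$. This bound is attained, and the statement is false for $C^\infty$ obstacles. The main ingredient is a unique continuation principle for the contact set, which we derive from the positivity of the force exerted by the obstacle.

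We then turn to branch points. We show that the free boundary has locally finite $(n-1)$-dimensional measure across them. In the plane we classify the blow-ups at branch points and prove that they are unique.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\R^m$ be a smooth domain whose complement, the \emph{obstacle}, is compact, and let $\Omega\subset\R^n$ be a bounded domain, with $m,n\ge2$. A \emph{minimizing constraint map} is a map $u\in W^{1,2}(\Omega;\overline M)$ that minimizes $\int_\Omega|Du|^2$ among $\overline M$-valued maps with the same trace. Let $\rho$ be the signed distance to $\partial M$, positive in $M$, and put
\[
\nu=\nabla\rho,\qquad w=\rho\circ u,\qquad f=\Hess\rho_u(Du,Du),\qquad K=\{w=0\}.
\]
Near a point of the contact set $K$ at which $u$ is continuous, $u$ is $C^{1,1}$ and
\begin{equation}\label{EL}
\Delta u=-f\chi_K\,\nu(u),\qquad \Delta w=f\chi_{\{w>0\}},
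\end{equation}
see \cite{D,FKS}. The \emph{free boundary} is $\Gamma=\Omega\cap\partial\{w>0\}$.

Figalli, Guerra, Kim and Shahgholian \cite{FGKS} proved that $\Gamma$ stays away from the discontinuities of $u$ if the obstacle is uniformly convex. They also found that $\Gamma$ may contain points of the branch set $\cB_0(u)=\{Du=0\}$, where \eqref{EL} degenerates, and they asked what $\Gamma$ looks like there. Once discontinuities are excluded, the basic remaining question is:
\begin{center}
\emph{How large is the set where the free boundary is not smooth?}
\end{center}
Even for a ball, the known results allow this set to be as large as $\Gamma$ itself. They view $w$ as a solution of a scalar obstacle problem, and so they only place the singular points with $f>0$ on $C^1$ hypersurfaces. No argument based on the scalar equation and on the smoothness of $f$ can reduce the dimension. Indeed, with $f\in C^\infty$ the singular set of the scalar problem can be an arbitrary closed subset of a hyperplane \cite{Sch}, and our $f$ need not even be $C^2$ (Example \ref{nodal}). We answer the question by working with the system.

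\subsection{A brief overview of the literature}
Partial regularity of constraint maps is due to Duzaar and Fuchs \cite{D,DF}. Their free boundaries were studied in \cite{FKS,FGKS}, and \cite{Survey} surveys the subject. More recent work treats the minimality of radial maps \cite{DLLM} and the regularity required of the target \cite{Liu}. The analysis of branch points in \cite{FGKS} concerns axially symmetric maps. For scalar problems with a prescribed degenerate forcing term, see \cite{Y,YLiu}.

For the scalar obstacle problem with analytic data in the plane, Sakai \cite{Sa} showed by complex analysis that singular points are isolated or form analytic curves. In higher dimensions, Figalli and Serra \cite{FSe} linearized the problem at singular points to the thin obstacle problem. Franceschini and Zato\'n \cite{FZ} then proved that, outside a set of dimension $n-2$, the solution has an expansion of every order at singular points. Their theorem covers the points of infinite order by a smooth hypersurface but does not bound their dimension any further. For the Bernoulli problem, Ferreri, Spolaor and Velichkov \cite{FSV} obtained codimension two bounds when an analytic hypersurface of contact is given in advance. In our setting no such hypersurface is given, and the main task is to produce one.

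\subsection{Main results}

\begin{thm}\label{main}
Let $M^c$ be smooth and uniformly convex, and let $u\in W^{1,2}(\Omega;\overline M)$ be a minimizing constraint map.
\begin{enumerate}
\item[(i)] The free boundary $\Gamma$ has locally finite $\cH^{n-1}$-measure.
\item[(ii)] If $\partial M$ is real analytic, then $\Gamma$ is a real-analytic hypersurface outside a relatively closed set of Hausdorff dimension at most $n-2$.
\end{enumerate}
\end{thm}

Part (ii) is optimal in two ways. The nodal set of any harmonic function occurs as a free boundary when the obstacle is a ball, so $n-2$ cannot be lowered. For $C^\infty$ uniformly convex obstacles, $\Gamma$ can be a Cantor set of positive length. See Section \ref{examples}.

The difficulty lies in the set $\Gamma_*$ of continuity points $x_0\in\Gamma$ at which
\[
w(x)=c\,(e\cdot(x-x_0))^2+o(|x-x_0|^2)\qquad\text{for some }c>0,\ |e|=1.
\]
There the contact set is a thin sheet, possibly with infinitely many holes. Take $x_0=0$, $e=e_n$, write $x=(x',x_n)$, and for small $r_0$ define the \emph{gap function}
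\[
\theta(x')=\min_{|x_n|\le r_0}w(x',x_n)+\diam\{x_n\in[-r_0,r_0]:w(x',x_n)=0\},
\]
with $\diam\emptyset=0$. It records either the height of the map above the obstacle or the thickness of the sheet. The next theorem needs no convexity.

\begin{thm}\label{ucp}
Let $\partial M$ be real analytic, let $u$ be a minimizing constraint map, and let $0\in\Gamma_*$. If $\theta(x')=O(|x'|^N)$ for every $N$, then near $0$ the map $u$ is harmonic and $K=\Gamma$ is a real-analytic hypersurface.
\end{thm}

Let us describe the proof. The force exerted by the obstacle has size $\mu=f\chi_K\,dx\ge0$. If we subtract from $u$ the Newtonian potential of the force acting in $B_t$, we obtain a harmonic map. The minimum along vertical lines of its signed distance to $\partial M$ is an analytic function $\psi_t(x')$. The key observation is that $\Delta^k\psi_t(0)$ is almost monotone in $t$, and that its increments control the moments
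\[
\int|y|^{-(2k+n-2)}\,d\mu(y).
\]
Cauchy's estimates then bound these moments. The idea resembles Pringsheim's theorem on power series with nonnegative coefficients. The nonlinearity restricts us to $k\le A\log(t^n/\mu(B_t))$. However, by working in the full complex domain of harmonic functions we can take $A$ as large as we wish, and this suffices to propagate smallness.

Our last result answers the question of \cite{FGKS} on branch points in the plane, with no symmetry assumption.

\begin{thm}\label{planar}
Let $n=2$, let $M^c$ be smooth and uniformly convex, and let $u$ be a minimizing constraint map. Let $x_0\in\Gamma\cap\cB_0(u)$, and let $k\ge2$ be the vanishing order of $u-u(x_0)$. There is $a>0$ such that $a^{-1}r^{-2k}w(x_0+rx)$ converges locally uniformly, as $r\to0$, to $|x|^{2k}g(\arg x)$, where either
\begin{enumerate}
\item[(a)] $g(\phi)=\frac12(1-b\cos(2k\phi-\phi_0))$ with $0\le b\le1$, or
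\item[(b)] $g(\phi)=\sin^2k(\phi-\phi_j)$ on $J$ disjoint arcs $(\phi_j,\phi_j+\pi/k)$, $1\le J<2k$, and $g=0$ elsewhere.
\end{enumerate}
\end{thm}

We do not prove uniqueness of blow-ups at branch points for $n\ge3$, nor that the exceptional set in Theorem \ref{main} has finite $\cH^{n-2}$-measure.

\subsection{Organization of the paper}
Section \ref{prelim} contains known results, examples and the harmonic approximation. Section \ref{moments} proves the moment inequality, and Section \ref{sucp} proves Theorem \ref{ucp}. Section \ref{sdim} proves Theorem \ref{main}(ii). Section \ref{branch} deals with branch points and proves Theorems \ref{main}(i) and \ref{planar}. The appendix shows that the regular part of $\Gamma$ is analytic.

\subsection{Notation}
Primes denote objects in $\R^{n-1}$ or $\C^{n-1}$. The dot product is extended bilinearly to complex vectors, and $\zeta^2=\zeta\cdot\zeta$. We write $\Pi$ for the projection onto $\partial M$ and $\cH^\sigma_\infty$ for Hausdorff content. For $n\ge3$, $G=c_n|x|^{2-n}$ is the fundamental solution of $-\Delta$. Constants may depend on $n$, $\partial M$ and local bounds for $u$.

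\section{Preliminaries}\label{prelim}

\subsection{Known results}
We use the following facts. In (K1) and (K2), $u$ is a minimizing constraint map and $M^c$ is smooth and uniformly convex.

\smallskip
(K1) The map $u$ is locally $C^{1,1}$ in a neighborhood of $\Gamma$ \cite[Theorem 1.1]{FGKS}. Hence $f\ge0$ is locally Lipschitz there. On $K$ we have $Dw=0$, so $f\ge c|Du|^2$.

\smallskip
(K2) Near $x_0\in\Gamma$ the set $\cB_0(u)$ has finite $\cH^{n-2}$-measure, and $\sup_{B_{2r}(z)}|Du|\le C\sup_{B_r(z)}|Du|$ for $z$ near $x_0$ and $r$ small. Moreover $u-u(x_0)=P(x-x_0)+O(|x-x_0|^{k+1/2})$ for a nonzero harmonic polynomial $P$, homogeneous of degree $k\geq1$, and this expansion may be differentiated once \cite[Section 7 and Appendix B]{FGKS}.

\smallskip
(K3) Let $w\ge0$ solve $\Delta w=f\chi_{\{w>0\}}$ with $f>0$ Lipschitz. Each free boundary point is regular or singular. Near a regular point, $\Gamma$ is a $C^1$ hypersurface with $K$ on one side. At a singular point $z$,
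\[
w(x)=\tfrac12H_z(x-z)\cdot(x-z)+o(|x-z|^2)
\]
locally uniformly in $z$, where $H_z\ge0$ has trace $f(z)$ and is continuous in $z$. The points with $\operatorname{rank}H_z\ge2$ form a set of dimension at most $n-2$ \cite{C98,Mon,FGS}. For a solution in $B_1$, the measure $\cH^{n-1}(\Gamma\cap B_{1/2})$ is bounded in terms of $\sup w$, $\inf f$ and $\|f\|_{C^{0,1}}$ \cite{C81}.

\smallskip
(K4) Let $V$ be continuous, superharmonic and even in $x_n$. Assume that $V\ge0$ on $\{x_n=0\}$ and that $V$ is harmonic outside $\Lambda=\{x_n=0,\ V=0\}$. Then the boundary of $\Lambda$ in $\{x_n=0\}$ has dimension at most $n-2$ \cite{FSp}.

\subsection{Examples}\label{examples}

\begin{ex}\label{nodal}
Let the obstacle be the unit ball. Put $\gamma(s)=(\cos s,\sin s,0,\dots,0)$ for $s\le0$ and $\gamma(s)=(1,s,0,\dots,0)$ for $s\ge0$. For a nonconstant harmonic function $h\in C^1(\overline\Omega)$, the map $u=\gamma\circ h$ solves \eqref{EL}, with $f=|Dh|^2(1+h_+^2)^{-3/2}$ and $\Gamma=\{h=0\}$. For any competitor $v$ we have $2u\cdot(v-u)\ge-|v-u|^2$ on $K$, so
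\[
\int|Dv|^2-\int|Du|^2\ge\int|D(v-u)|^2-\int_K|Dh|^2|v-u|^2.
\]
After multiplying $h$ by a small constant, Poincar\'e's inequality shows that $u$ is minimizing. For $h=cx_1x_2$, the set $\Gamma$ is singular along $\{x_1=x_2=0\}$.
\end{ex}

\begin{ex}
The harmonic map $u(z)=\frac12(z+1/\bar z)$ on $\{\frac12<|z|<2\}$ satisfies $|u|\ge1$, with equality exactly on the unit circle. Given a closed subset $F$ of that circle, choose a $C^2$-small smooth function $g\ge0$ with zero set $F$. The obstacle $\{|y|\le1-g(y/|y|)\}$ is smooth and uniformly convex, $u$ is minimizing, and $\Gamma=F$. Products with $\R^{n-2}$ give examples in every dimension.
\end{ex}

\subsection{Complex extensions}\label{standing}
From here to the end of Section \ref{scover}, $\partial M$ is analytic and $0\in\Gamma_*$. We use only \eqref{EL} and the $C^{1,1}$ regularity of $u$, so we may add a variable on which $u$ does not depend. This does not affect Theorem \ref{ucp}, and it raises all dimensions by one. We therefore assume that \emph{$n\ge3$ is odd}. After a rotation and a dilation,
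\[
w(x)=\tfrac12x_n^2+o(|x|^2),\qquad f(0)=1.
\]
We work in a neighborhood of $0$ in which $f\ge\frac12$, and we set $\mu=f\chi_K\,dx$.

The \emph{Lie norm} on $\C^n$ is given by $\|\zeta\|^2=|\zeta|^2+(|\zeta|^4-|\zeta^2|^2)^{1/2}$. It is a complex norm that agrees with the Euclidean norm on $\R^n$. Its balls are denoted by $\cL_t(z)$, and by $\cL'_t(z')$ in $\C^{n-1}$. For real $y$ with $|y|>\|\zeta\|$ one has $|(\zeta-y)^2|\ge(|y|-\|\zeta\|)^2$. By the Poisson formula, a harmonic function $h$ in $B_t(z)$ therefore extends holomorphically to $\cL_t(z)$, with $|h|\le C_\eta\sup_{B_t(z)}|h|$ on $\cL_{(1-\eta)t}(z)$; see \cite{Si}. We also recall the two-constants theorem: if $\psi$ is holomorphic and $|\psi|\le1$ on $\cL'_{3t/4}$, then
\begin{equation}\label{twoc}
\sup_{\cL'_{t/2}}|\psi|\le\Big(\sup_{B'_{t/10}}|\psi|\Big)^{c},\qquad c=c(n)>0.
\end{equation}

\subsection{Flat balls}
We call $B=B_t(z)$ \emph{$\e$-flat} if $|z|+t\le\e$ and $|w-\frac12(x_n-z_n)^2|\le\e t^2$ in $B$. For such a ball put
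\[
h_B=u-G*(\chi_B\,\nu(u)\mu),\qquad p_B=\rho\circ h_B.
\]
By \eqref{EL}, $h_B$ is harmonic in $B$. In the next two lemmas $\eta\in(0,\frac1{10}]$ is fixed and $\e$ is small in terms of $\eta$. The symbol $o(\cdot)$ refers to $\e\to0$, and constants may depend on $\eta$.

\begin{lem}\label{flat}
If $B=B_t(z)$ is $\e$-flat, then $\mu(B)=o(t^n)$ and the following hold.
\begin{enumerate}
\item[(a)] In $B$, $|u-h_B|+|w-p_B|\le C\mu(B)^{2/n}$ and $|Dw-Dp_B|\le C\mu(B)^{1/n}$.
\item[(b)] On $\cL_{(1-\eta/4)t}(z)$, the functions $p_B$ and $\nu(h_B)$ are holomorphic, $p_B=\frac12(\zeta_n-z_n)^2+o(t^2)$, and $\nu(h_B)=\nu(u(0))+o(1)$.
\item[(c)] For $\zeta'\in\cL'_{(1-\eta)t}(z')$, the function $D_np_B(\zeta',\cdot)$ has a unique zero $S_B(\zeta')$ in $\{|\zeta_n-z_n|\le\eta t/2\}$. The function $S_B$ is holomorphic and real at real points, with $S_B-z_n=o(t)$ and $DS_B=o(1)$.
\item[(d)] If $y\in K\cap B_{(1-\eta)t}(z)$, then $|y_n-S_B(y')|\le C\mu(B)^{1/n}$.
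\end{enumerate}
\end{lem}

\begin{proof}
Flatness confines $K\cap B$ to $\{|x_n-z_n|\le\sqrt{2\e}\,t\}$, so $\mu(B)=o(t^n)$. Since $\mu$ has bounded density, (a) follows by rearrangement.

The map $h_B$ differs from the first-order Taylor polynomial of $u$ at $z$ by $O(t^2)$ in $B$, and hence in $\cL_{(1-\eta/8)t}(z)$. We have $w(z)=O(t^2)$ and $Dw(z)=O(t)$. Expanding the analytic function $\rho$ at $u(z)$ thus gives $|p_B|\le Ct^2$ in that Lie ball. The expansion in (b) holds on the real ball by (a), and so on the complex one by Vitali's theorem.

Rouch\'e's theorem and Cauchy's estimates give (c). Finally, if $y\in K$ then $Dw(y)=0$, so $|D_np_B(y)|\le C\mu(B)^{1/n}$. Since $D_{nn}p_B=1+o(1)$, this proves (d).
\end{proof}

We define $X_B(\zeta')=(\zeta',S_B(\zeta'))$, the function $\psi_B=p_B\circ X_B=o(t^2)$, and the \emph{excess}
\[
\delta(z,t)=\mu(B)+t^{n-2}\sup_{\cL'_{t/2}(z')}|\psi_B|.
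\]
For real $x$ with $|x'-z'|\le t/2$ and $|x_n-z_n|\le t/2$, Taylor's formula gives
\begin{equation}\label{factor}
p_B(x)=\psi_B(x')+\tfrac12F_B(x)(x_n-S_B(x'))^2.
\end{equation}
After rescaling $B$ to the unit ball, $F_B\to1$ and $S_B\to0$ in $C^2$ as $\e\to0$.

\begin{lem}\label{pert}
Let $\tilde B=B_{\tilde t}(\tilde z)\subset B=B_t(z)$ be $\e$-flat, with $\tilde t\ge\eta t$. Put $g=G*(\chi_{B\setminus\tilde B}\,\nu(u)\mu)$. Then, on $\cL'_{(1-\eta)\tilde t}(\tilde z')$,
\[
\psi_{\tilde B}=\psi_B+\nu(h_B(X_B))\cdot g(X_B)+O\big(t^{2-2n}\mu(B)^2\big).
\]
In particular, $|\psi_{\tilde B}-\psi_B|\le Ct^{2-n}\mu(B)$ there.
\end{lem}

\begin{proof}
Apply Lemma \ref{flat} with $\eta^2$ in place of $\eta$, and note that $\tilde z_n-z_n=o(t)$. We have $h_{\tilde B}=h_B+g$, and $|g|\le\beta:=Ct^{2-n}\mu(B)$ on $\cL_{(1-\eta/4)\tilde t}(\tilde z)$. Hence $p_{\tilde B}=p_B+\nu(h_B)\cdot g+O(\beta^2)$. By Cauchy's estimates, $|S_{\tilde B}-S_B|\le C\beta/t$. Since $S_{\tilde B}$ is a critical point, $\psi_{\tilde B}=p_{\tilde B}(X_B)+O(\beta^2/t^2)$.
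\end{proof}

Applying the lemma along a dyadic chain of balls and summing a geometric series, we obtain
\begin{equation}\label{comp}
\delta(\tilde z,\tilde t)\le C_1\delta(z,t)\qquad\text{if }|\tilde z-z|\le t/4,\quad\tilde t\le t/4,
\end{equation}
provided that $B_t(z)$ and the balls $B_\tau(\tilde z)$, $\tilde t\le\tau\le t/4$, are $\e$-flat with $\e$ small.

\section{A moment inequality for the contact measure}\label{moments}

Put $d=n-1$, which is even, and $\beta=(n-2)/2$. For $\psi$ holomorphic near $0\in\C^d$, let $\ell_k\psi$ be the coefficient of $t^{2k}$ in $\fint_{\mathbb S^{d-1}}\psi(t\omega)\,d\omega$. With $(x)_k$ the rising factorial, Pizzetti's formula and Cauchy's estimate give
\begin{equation}\label{lk}
\ell_k\psi=\frac{\Delta^k\psi(0)}{4^kk!\,(d/2)_k},\qquad|\ell_k\psi|\le r^{-2k}\sup_{\cL'_r}|\psi|.
\end{equation}
We first show that $\ell_k$ is positive on the Newtonian kernel restricted to a nearly flat analytic graph, uniformly in $k$. The contour below is a two-variable version of those used in singularity analysis \cite{FO}.

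\begin{lem}\label{kernel}
For each $\eta\in(0,\frac1{10}]$ there is $\e_1>0$ with the following property. Let $k\ge1$ and let $e\in\R^d$ be a unit vector. Let $\varphi,\sigma$ be holomorphic on $\cL'_{1+\eta}$ and real at real points, with
\[
|\varphi-1|\le\e_1,\qquad|\sigma(\zeta)|\le\e_1(|\zeta-e|+1/k).
\]
Then $\ell_k\big[\varphi\,((\zeta-e)^2+\sigma^2)^{-\beta}\big]\ge c/k$, where $c=c(n)>0$.
\end{lem}

\begin{proof}
If $\varphi=1$ and $\sigma=0$, then \eqref{lk} gives the value $(\beta)_k(1/2)_k/((d/2)_k\,k!)\ge2c/k$. It suffices to show that in general the value differs from this by at most $C_\eta\e_1/k$.

For a real unit vector $\xi\perp e$ and $a,b\in\C$, put $\zeta=\frac{a+b}2e+\frac{a-b}{2i}\xi$. Then
\[
\|\zeta\|=\max(|a|,|b|),\qquad(\zeta-e)^2=(1-a)(1-b),\qquad|\zeta-e|\le|1-a|+|1-b|.
\]
The choice $a=te^{i\vartheta}$, $b=te^{-i\vartheta}$ gives $\zeta=t(\cos\vartheta\,e+\sin\vartheta\,\xi)$ and $\sin^2\vartheta=-(a-b)^2/(4ab)$. The spherical measure has density $\sin^{d-2}\vartheta$, and $d$ is even. Integration in $\vartheta\in[-\pi,\pi]$ selects the diagonal Laurent coefficients. Therefore
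\begin{equation}\label{torus}
\ell_k\psi=c_d\fint_\xi\oint\!\!\oint\psi(\zeta)\Big(-\frac{(a-b)^2}{4ab}\Big)^{(d-2)/2}\frac{da\,db}{(2\pi i)^2(ab)^{k+1}},
\end{equation}
where the integral is over a small torus around the origin.

Let $\kappa=\eta/10$. For $0\le\tau\le1$ and $\lambda\ge1/k$, consider the torus
\begin{align*}
\log a&=i\vartheta_1+\kappa(2\tau|\vartheta_1|-|\vartheta_2|)-\lambda,\\
\log b&=i\vartheta_2+\kappa(2\tau|\vartheta_2|-|\vartheta_1|)-\lambda,\qquad|\vartheta_1|,|\vartheta_2|\le\pi.
\end{align*}
On it $|a|,|b|<1+\eta$ and $a,b\notin[1,\infty)$. Moreover
\[
|\vartheta_1|+\big|\log|a|\big|\ge\tfrac12|\vartheta_1|+\kappa|\vartheta_2|+\lambda,
\]
and symmetrically for $b$. Thus $|1-a|$ and $|1-b|$ are both comparable to $\min(1,|\vartheta_1|+|\vartheta_2|+\lambda)$, with constants depending on $\eta$. It follows that $|\sigma|^2\le C_\eta\e_1^2|1-a||1-b|$. So the function
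\[
\psi=\varphi\,(1-a)^{-\beta}(1-b)^{-\beta}\Big(1+\frac{\sigma^2}{(1-a)(1-b)}\Big)^{-\beta}
\]
is holomorphic near all these tori. By Stokes' theorem we may deform the small torus in \eqref{torus} to the one with $\tau=1$ and $\lambda=1/k$.

On that torus, writing $\varrho=|\vartheta_1|+|\vartheta_2|+1/k$, we have $|ab|^{-k}\le Ce^{-\kappa k\varrho}$ and $|a-b|\le C\varrho$. Also, $\psi$ differs from $(1-a)^{-\beta}(1-b)^{-\beta}$ by at most $C_\eta\e_1\varrho^{-2\beta}$. Since $d-2-2\beta=-1$, the error is at most
\[
C_\eta\e_1\iint\varrho^{-1}e^{-\kappa k\varrho}\,d\vartheta_1d\vartheta_2\le C_\eta\e_1/k.\qedhere
\]
\end{proof}

\begin{prop}[Moment inequality]\label{moment}
For every $A\ge1$ there is $\e>0$ with the following property. Let $k\ge1/\e$ be an integer, let $q=2k+n-2$, and let $0<s\le r/2$. Suppose that, for all $t\in[s,r]$, the ball $B_t(z)$ is $\e$-flat and $\mu(B_t(z))\le e^{-k/A}t^n$. Then
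\begin{equation}\label{mi}
\mu(B_t(z))\le\Big(\frac{5t}s\Big)^q\delta(z,s)+\Big(\frac{5t}r\Big)^qr^n\qquad\text{for }s\le t\le r/2.
\end{equation}
\end{prop}

\begin{proof}
Take $z$ as the origin, and index $h,S,X,\psi$ by the radius. Let $\eta=1/(100A)$ and $t_i=(1+3\eta)^is$, and let $I$ be the last index with $t_I\le r$. Fix $0\le i\le I-2$, and put $t=t_{i+2}$ and $R_i=B_{t_{i+1}}\setminus B_{t_i}$. Apply Lemma \ref{pert} to $B_{t_i}\subset B_t$ and to $B_{t_{i+1}}\subset B_t$, and subtract. On $\cL'_{(1-\eta)t_i}$ we get
\begin{equation}\label{incr}
\psi_{t_i}-\psi_{t_{i+1}}=\int_{R_i}\nu(h_t(X_t))\cdot\nu(u(y))\,G(X_t-y)\,d\mu(y)+O_A\big(t^{2-2n}\mu(B_t)^2\big).
\end{equation}

Let $y\in K\cap R_i$. Then $|y'|\ge t/2$ and $(1+\eta)|y'|\le(1-\eta)t$. By Lemma \ref{flat}(d),
\[
|y_n-S_t(y')|\le C_A\,t\,e^{-k/(An)}\le\e_1|y'|/k
\]
if $k$ is large. Together with Lemma \ref{flat}(b),(c), this shows that Lemma \ref{kernel} applies with
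\[
e=\frac{y'}{|y'|},\qquad\sigma(\zeta)=\frac{S_t(|y'|\zeta)-y_n}{|y'|},\qquad\varphi(\zeta)=\nu\big(h_t(X_t(|y'|\zeta))\big)\cdot\nu(u(y)).
\]
Hence $\ell_k$ of the integrand in \eqref{incr} is at least $ck^{-1}|y'|^{-q}\ge ck^{-1}|y|^{-q}$.

By \eqref{lk}, $\ell_k$ of the error term in \eqref{incr} is at most
\[
C_A\,e^{16\eta k}\,t^{-q}\mu(B_t)\,\frac{\mu(B_t)}{t^n}\le C_A\,e^{-k/(2A)}\,t^{-q}\mu(B_t).
\]
Put $\mathcal M=\int_{B_{t_{I-1}}\setminus B_s}|y|^{-q}d\mu$, and note that $t_{I-1}\ge r/2$. Summing over $i$, and using $\mu\ge0$, we obtain
\[
\frac ck\mathcal M\le\ell_k\psi_s-\ell_k\psi_{t_{I-1}}+C_Ae^{-k/(2A)}\big(\mathcal M+s^{-q}\mu(B_s)+(2/r)^qr^n\big).
\]
For large $k$ the term containing $\mathcal M$ on the right is absorbed. By \eqref{lk} and $|\psi_{t_{I-1}}|\le r^2$,
\[
\mathcal M\le Ck\big((2/s)^q\delta(z,s)+(4/r)^qr^n\big).
\]
Since $\mu(B_t)\le\mu(B_s)+t^q\mathcal M$ for $s\le t\le r/2$, we get \eqref{mi} for large $k$.
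\end{proof}

\section{Unique continuation for the contact set}\label{sucp}

We now prove Theorem \ref{ucp}. Since $w=\frac12x_n^2+o(|x|^2)$, all zeros and minimum points of $w(x',\cdot)$ in $[-r_0,r_0]$ satisfy $|x_n|\le|x'|$. Below, $a>0$ is small. We begin by relating $\theta$ to flat balls.

\begin{lem}\label{gap}
Let $|z|\le2a$ and $0<s\le a$.
\begin{enumerate}
\item[(a)] Suppose that $B_t(z)$ is $\e$-flat for $s\le t\le10a$, with $\e$ small. If $s\le t\le a$ and $B=B_t(z)$, then
\[
\mu(B)\le Ct^{n-1}\sup_{B'_t(z')}\theta,\qquad|\theta-\psi_B|\le C\mu(B)^{1/n}\quad\text{in }B'_{t/2}(z').
\]
\item[(b)] Given $\e>0$, let $a$ be small enough. If $w(z)\le s^3$ and $\theta(y')\le(|y'-z'|+s)^3$ for $|y'|\le100a$, then $B_t(z)$ is $\e$-flat for $s\le t\le10a$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first estimate is Fubini's theorem. Let $|x'-z'|<t/2$ and $t\le\tau:=2|x_n-z_n|\le10a$. Flatness of $B_\tau(z)$ gives $w(x)\ge(\frac18-\e)\tau^2>w(x',z_n)$. So the zeros and minimum points of $w(x',\cdot)$ lie in $|x_n-z_n|<t/2$. The second estimate now follows from \eqref{factor} and Lemma \ref{flat}(a),(d).

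(b) Here $o(\cdot)$ refers to $a\to0$. The function $W=w-G*(\chi_{B_{100a}}\mu)$ satisfies $\Delta W=f$ and $W=\frac12x_n^2+o(a^2)$ in $B_{100a}$. By Schauder estimates, $D^2W=e_n\otimes e_n+o(1)$ in $B_{50a}$.

Let $s\le t\le10a$. Since $\mu(B_{2t}(z))\le Ct^{n+2}$, the potential of $\chi_{B_{2t}(z)}\mu$ is $o(t^2)$. In $B_t(z)$, the Hessian of the potential of the rest of $\chi_{B_{100a}}\mu$ is bounded by
\[
C\int_{B'_{100a}}\theta(y')(|y'-z'|+s)^{-n}\,dy'\le Ca^2.
\]
Thus $w=l+\frac12(x_n-z_n)^2+o(t^2)$ in $B_t(z)$, with $l$ affine. From $w(z)\le s^3$ we get $l(z)=o(t^2)$, and then $w\ge0$ forces $Dl=o(t)$.
\end{proof}

The next lemma is a three-ball inequality. It is essential that $\alpha$ does not depend on $A$.

\begin{lem}\label{three}
There is $\alpha>0$ such that for every $A\ge1$ there is $\e>0$ with the following property. Let $|z|\le2a$ and $100s\le a$, and let $B_t(z)$ be $\e$-flat for $s\le t\le10a$. If $\Lambda\ge\e^{-1}\log(1/s)$ and
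\[
\theta\le e^{-\Lambda}\ \text{ in }B'_s(z'),\qquad\theta\le e^{-\Lambda/A}\ \text{ in }B'_{100s}(z'),
\]
then $\theta\le e^{-\alpha\Lambda}$ in $B'_{5s}(z')$.
\end{lem}

\begin{proof}
The constants $c_i>0$ below do not depend on $A$. By Lemma \ref{gap}(a) and \eqref{twoc}, we have $\delta(z,s)\le e^{-c_1\Lambda}$. Also $\mu(B_t(z))\le e^{-\Lambda/(2A)}t^n$ for $s\le t\le100s$. Apply Proposition \ref{moment} with $r=100s$, $t=10s$ and $k=\lfloor c_2\Lambda\rfloor$, where $c_2\le\frac12$ is small. For $B=B_{10s}(z)$ it gives
\[
\mu(B)\le50^qe^{-c_1\Lambda}+2^{-q}\le e^{-c_3\Lambda}.
\]
By Lemma \ref{gap}(a), $|\psi_B|\le e^{-c_4\Lambda}$ in $B'_s(z')$. By \eqref{twoc}, $|\psi_B|\le e^{-c_5\Lambda}$ in $B'_{5s}(z')$. A last application of Lemma \ref{gap}(a) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ucp}]
Put $L(r)=-\log\sup_{B'_r}\theta$, allowing the value $+\infty$.

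\smallskip
\emph{Step 1. For every $p\ge1$, we have $L(r)\ge r^{-p}$ for all small $r$.}

The balls $B_t$ centered at $0$ are $\e$-flat with $\e\to0$ as $t\to0$. By Lemma \ref{gap}(a) and \eqref{twoc}, $\delta(0,t)=O(t^N)$ for every $N$. Let $\hat\mu(r)=\sup_{t\le r}t^{-n}\mu(B_t)$ and fix $A$. If $r$ is small and $\hat\mu(r)>0$, apply Proposition \ref{moment} with $k=\lfloor A\log(1/\hat\mu(r))\rfloor$ and let $s\to0$. We get $\mu(B_t)\le(5t/r)^qr^n$ for $t\le r/2$. Hence
\[
\hat\mu(r/20)\le5^n4^{2-2k}\le\hat\mu(r)^A.
\]
Since $A$ is arbitrary, iteration gives $\mu(B_t)\le\exp(-t^{-p})$ for every $p$ and all small $t$.

Write $\psi_t=\psi_{B_t}$, and let $\psi_t^{(j)}$ be its homogeneous part of degree $j$. Since $\delta(0,t)$ vanishes to infinite order, $\psi_t^{(j)}\to0$ as $t\to0$. By Lemma \ref{pert}, $|\psi_t-\psi_{t/2}|\le Ct^{2-n}\mu(B_t)$ on $\cL'_{t/4}$. With $t_i=2^{-i}r$, Cauchy's estimates therefore give
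\[
\sup_{\cL'_{r/4}}|\psi_r^{(j)}|\le C\sum_{i\ge0}2^{ij}t_i^{2-n}\exp(-t_i^{-p})\le\exp(-r^{-p}/3)\qquad\text{if }j\le r^{-p}/2.
\]
For all $j$ the left side is at most $2^{-j}$, because $|\psi_r|\le1$ on $\cL'_{r/2}$. Summing in $j$ and using Lemma \ref{gap}(a), we find $L(r/4)\ge cr^{-p}$. As $p$ is arbitrary, Step 1 follows.

\smallskip
\emph{Step 2. Propagation of smallness.}

Fix $T\ge1$ with $\alpha e^T\ge4$, and set $p=4T$, $\Theta=100T$ and $A=e^{101T}$. Take $\e$ from Lemma \ref{three}. Choose $a$ so small that Lemma \ref{gap}(b) applies and $L(r)\ge r^{-p}$ for $r\le101a$. Define
\[
\lambda_j=2^{j+2}(\Theta+2)/a,\qquad a_0=a,\qquad a_{j+1}=a_j-(\Theta+2)/\lambda_j.
\]
Then $a_j>a/2$ for all $j$. We claim that
\begin{equation}\label{ind}
L(r)\ge2^jr^{-p}\qquad\text{for }0<r\le a_j,\quad j\ge0.
\end{equation}
This holds for $j=0$. Assume it up to the index $j$. Put $\Phi(r)=r^pL(r)e^{\lambda_j(r-a_j)}$ and $\kappa=\inf_{(0,a_j]}\Phi>0$. We may assume $\kappa<\infty$. Choose $r$ with $\Phi(r)\le2\kappa$.

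If $r>a_j-\Theta/\lambda_j$, then $2\kappa\ge2^je^{-\Theta}$. For $t\le a_{j+1}$ this gives $t^pL(t)\ge\kappa e^{\Theta+2}\ge2^{j+1}$, which is \eqref{ind} for $j+1$. It remains to rule out
\begin{equation}\label{inside}
r\le a_j-\Theta/\lambda_j.
\end{equation}
Assume \eqref{inside} and set $s=T/(\lambda_j+p/r)$. Then $s\le r/4$ and $r+100s\le a_j$. Since $\Phi\ge\Phi(r)/2$ and $\log(r/t)\ge(r-t)/r$, we have $L(t)\ge\frac12L(r)e^{T(r-t)/s}$ for $t\le a_j$. With $\Lambda=\frac12e^TL(r)$, this yields
\begin{equation}\label{two}
L(r-s)\ge\Lambda,\qquad L(r+100s)\ge\Lambda/A.
\end{equation}
Also $s\ge c2^{-j}r$ and $\Lambda\ge2^jr^{-p}$, so $\Lambda\ge\e^{-1}\log(1/s)$ if $a$ is small.

Let $|z'|\le r-2s$, and let $z_n$ be a minimum point of $w(z',\cdot)$. We check the hypothesis of Lemma \ref{gap}(b). Given $|y'|\le100a$, put $D=|y'-z'|+s$. Let $i\le j$ be the largest index with $|y'|<a_i$, and let $i=0$ if there is none. Then $\theta(y')\le\exp(-2^i|y'|^{-p})$. Moreover,
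\[
D\ge c2^{-i}|y'|.
\]
For $i=j$ this follows from $D\ge s\ge c2^{-j}r$ and $|y'|\le r+D$. For $i<j$ it follows from $|y'|\ge a_{i+1}$ and $r\le a_{i+1}-\Theta/\lambda_{i+1}$. The constant $c$ is independent of $a$ and $j$. Hence $\theta(y')\le D^3$ if $a$ is small, and in particular $w(z)\le s^3$.

So $B_t(z)$ is $\e$-flat for $s\le t\le10a$. By \eqref{two} and Lemma \ref{three}, $\theta\le e^{-\alpha\Lambda}$ in $B'_{5s}(z')$. These balls cover $B'_r$, so $L(r)\ge\alpha\Lambda\ge2L(r)$. This is impossible because $0<L(r)<\infty$, and \eqref{ind} is proved.

\smallskip
\emph{Step 3. Conclusion.} By \eqref{ind}, $\theta=0$ in $B'_{a/2}$. Near $0$, every vertical line therefore meets $K$ in exactly one point. Thus $\mu=0$, the map $u$ is harmonic, and $w$ is analytic. Since $D_{nn}w(0)=1$, the set $K$ is the analytic graph $\{D_nw=0\}$.
\end{proof}

\section{The dimension of the singular set}\label{sdim}

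\subsection{Points of finite order}\label{scover}
We show that singular points are sparse at every scale where the excess does not decay quickly. As in \cite{FSe,FZ}, the linearized problem is the thin obstacle problem.

\begin{lem}\label{sparse}
There is $c_0=c_0(n)\in(0,\frac1{10})$ such that, given $\sigma>n-2$ and $\beta,\xi>0$, the following holds for small $\e$. Let $E$ be a set such that $B_t(x)$ is $\e$-flat for all $x\in E$ and $0<t\le r$. If $z\in E$ and $\delta(z,c_0r)>\beta\delta(z,r)$, then
\[
\cH^\sigma_\infty(E\cap B_{c_0r}(z))\le\xi r^\sigma.
\]
\end{lem}

\begin{proof}
Suppose that the lemma fails along $\e_j\to0$, for balls $B_{r_j}(z_j)$. Rescale these balls to $B_1$, dividing $w,p,\psi$ by $r_j^2$. Denote the rescaled objects by $w_j,f_j,\mu_j,K_j,E_j,p_j,\psi_j,S_j,F_j$. Put $d_j=r_j^{-n}\delta(z_j,r_j)$, which is positive by \eqref{comp} and tends to $0$. Put also
\[
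U_j=G*(\chi_{B_1}\mu_j),\qquad Q_j=\tfrac12F_j\,(x_n-S_j)^2.
\]
Along a subsequence, $\psi_j/d_j\to\psi_\infty$ locally uniformly in $\cL'_{1/2}$. Also $\chi_{B_1}\mu_j/d_j\rightharpoonup\mu_\infty$, a measure supported in $\{x_n=0\}$. Let $U=G*\mu_\infty$, so that $U_j/d_j\to U$ in $L^1_{\rm loc}$.

\smallskip
\emph{Step 1. The limit problem.} The normals involved all tend to $\nu(u(0))$. So \eqref{factor} and the definition of $h_B$ give
\begin{equation}\label{wj}
w_j=Q_j+\psi_j+(1+o(1))U_j\qquad\text{in }\overline{B_{1/2}}.
\end{equation}
Hence $U_j\le Cd_j$ on $K_j\cap\overline{B_{1/2}}$. The maximum principle for the potential of $\chi_{B_{1/2}}\mu_j$ then gives $U_j\le Cd_j$ in $B_{1/3}$.

If $x\in B_{1/3}$ is a limit of points of $K_j$, then \eqref{wj} and lower semicontinuity of potentials give $\psi_\infty(x')+U(x)\le0$. This applies in particular on $\supp\mu_\infty$. Next, integrate $w_j(x',S_j(x'))\ge0$ against a nonnegative test function of $x'$. The corresponding single layer potentials converge uniformly, so $\psi_\infty+U\ge0$ a.e.\ in $B'_{1/3}$. The inequality holds everywhere in $B'_{1/3}$, because $U(x',0)$ is the limit of its averages over small discs centered at $x'$. Thus $U=-\psi_\infty$ on $\supp\mu_\infty\cap B_{1/3}$. By the continuity principle for potentials \cite[Chapter I]{La}, $U$ is continuous in $B_{1/3}$.

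For a suitable $c_0(n)$, the series $\Psi=\sum_i(-1)^ix_n^{2i}\Delta^i\psi_\infty(x')/(2i)!$ converges in $B_{2c_0}$ to an even harmonic function. Then $V=\Psi+U$ satisfies the hypotheses of (K4) in $B_{2c_0}$, and the limit points of $E_j$ there lie in $\Lambda$.

We claim that $V\not\equiv0$. Otherwise $\mu_\infty(B_{2c_0})=0$, so $\mu_j(B_{c_0})=o(d_j)$. By Lemma \ref{pert}, $d_j^{-1}$ times the rescaling of $\psi_{B_{c_0r_j}(z_j)}$ converges uniformly on $\cL'_{c_0/2}$ to the holomorphic extension of $V(\cdot,0)=0$. This contradicts $\delta(z_j,c_0r_j)>\beta\delta(z_j,r_j)$.

Let $\Lambda^-$ be the set of points in the relative interior of $\Lambda$ at which $D_nV(x',0^+)<0$. In that relative interior, $D_nV(\cdot,0^+)\le0$ is analytic by odd reflection. It cannot vanish on an open set, since $V\not\equiv0$. By (K4), the relatively closed set $\Lambda\setminus\Lambda^-$ has dimension at most $n-2$. It suffices to show that $E_j$ has no limit point in $\Lambda^-$. Indeed, a finite open cover of $(\Lambda\setminus\Lambda^-)\cap\overline{B_{c_0}}$ with small $\sigma$-content then covers $E_j\cap B_{c_0}$ for large $j$, a contradiction.

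\smallskip
\emph{Step 2. Two estimates.} On $K_j\cap B_{1/4}$ we have $U_j/d_j\le-\psi_\infty+o(1)\le U+o(1)$. So for each $\tau>0$ and large $j$, the function $(U_j/d_j-U-\tau)_+$ is subharmonic in $B_{1/4}$. It tends to $0$ in $L^1$, hence locally uniformly. By \eqref{wj},
\begin{equation}\label{upper}
(w_j-Q_j)/d_j\le V+Cx_n^2+o(1)\qquad\text{locally uniformly in }B_{2c_0}.
\end{equation}

Next, in the original variables, $\Delta p_B=\Hess\rho_{h_B}(Dh_B,Dh_B)$. Since $\nabla^2\rho\,\nu=0$, we have $|\nabla^2\rho(u(x))\,\nu(u(y))|\le C|x-y|$. Therefore
\[
|\nabla^2\rho(u)(Du-Dh_B)|+|u-h_B|\le C\,G*(\chi_B\mu),
\]
and the same bound holds for $|f-\Delta p_B|$. Together with Cauchy's estimates for $\psi_j$, this gives
\begin{equation}\label{lapQ}
|\Delta Q_j-f_j|\le Cd_j\qquad\text{in }B_{1/4}.
\end{equation}

\smallskip
\emph{Step 3. A barrier.} Suppose that $x_j\in E_j$ and $x_j\to x_*\in\Lambda^-$. For some $b>0$ we have $V+Cx_n^2\le-2b|x_n|$ near $x_*$. Put
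\[
\tau_j=(|x_n-S_j(x')|-bd_j)_+,\qquad\bar w_j=\tfrac12F_j\tau_j^2+d_j\big(|x'-x_j'|^2-N\tau_j^2\big).
\]
For large $j$, $\bar w_j$ is nonnegative and $C^{1,1}$. Where $\tau_j=0$ we have $\Delta\bar w_j=2(n-1)d_j\le f_j$. Where $\tau_j>0$ we have $\Delta\bar w_j\le\Delta Q_j+Cd_j-Nd_j$. By \eqref{lapQ}, we can fix $N$ so that $\Delta\bar w_j\le f_j$ near $x_*$. Moreover,
\[
(\bar w_j-Q_j)/d_j\to-b|x_n|+|x'-x_*'|^2-Nx_n^2\qquad\text{uniformly}.
\]
On $\partial B_\varrho(x_*)$, with $\varrho<b/N$ small, this limit is strictly larger than $-2b|x_n|$. By \eqref{upper}, $w_j\le\bar w_j$ on that sphere. On $\{w_j>\bar w_j\}$ we have $\Delta w_j=f_j\ge\Delta\bar w_j$, so $w_j\le\bar w_j$ in $B_\varrho(x_*)$.

Thus $w_j$ vanishes on the vertical segment $\{x'=x_j',\ \tau_j=0\}$, which has positive length. But all balls centered at $x_j$ of radius at most $1$ are flat, so $x_j$ is the only nearby zero of $w_j$ on that vertical line. This contradiction ends the proof.
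\end{proof}

For $x\in\Gamma_*$, let $\theta_x$ be the gap function in coordinates adapted to $x$.

\begin{prop}\label{finite}
The set of $x\in\Gamma_*$ at which $\theta_x$ does not vanish to infinite order has Hausdorff dimension at most $n-2$.
\end{prop}

\begin{proof}
Fix $N$, and let $\Gamma_N$ be the set of $x\in\Gamma_*$ such that $\sup_{B'_t}\theta_x\ge t^N$ along a sequence $t\to0$. Put $N'=nN+1$, and fix $\sigma>n-2$ and $\gamma>0$. It suffices to show that $\cH^{\sigma+\gamma N'}(\Gamma_N)=0$ near each point of $\Gamma_*$, which we take to be $0$. By (K3), given $\e$, there are a neighborhood $E$ of $0$ in $\Gamma_*$ and $r_*>0$ such that $B_t(x)$ is $\e$-flat for $x\in E$ and $t\le r_*$.

For $x\in E$, the lines that define $\theta_x$ are nearly vertical, so they cross the graph of $S_{B_t(x)}$ transversally. Lemma \ref{flat}(a),(d) and $|\psi_{B_t(x)}|\le t^2$ then give $\sup_{B'_{t/8}}\theta_x\le C\delta(x,t)^{1/n}$ for small $t$. Hence
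\begin{equation}\label{order}
x\in E\cap\Gamma_N\quad\Longrightarrow\quad\delta(x,t)\ge t^{N'}\ \text{ along a sequence }t\to0.
\end{equation}

For $z\in E$ and $r\le r_*$, call $E\cap B_{c_0r/4}(z)$ the \emph{core} of $(z,r)$. We cover it by the cores of \emph{children} $(z_i,r_i)$, with $z_i$ in the core and $r_i\le c_0r/4$, so that
\begin{equation}\label{children}
\sum_ir_i^\sigma\le C_2r^\sigma,\qquad\sum_ir_i^\sigma\delta(z_i,r_i)^\gamma\le\tfrac12r^\sigma\delta(z,r)^\gamma.
\end{equation}
Here $C_2=C_2(n)$ is the number of children of radius $c_0r/4$ needed to cover a core. Choose $\beta$ with $C_2(C_1\beta)^\gamma\le\frac12$. If $\delta(z,c_0r)\le\beta\delta(z,r)$, these children satisfy \eqref{children} by \eqref{comp}. Otherwise, Lemma \ref{sparse} provides children with $\sum r_i^\sigma\le C\xi r^\sigma$. Then \eqref{comp} gives \eqref{children} if $\xi$ is small. This fixes $\e$.

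Iterate this construction, starting from any $(z,r)$. The sum of $r^\sigma\delta^\gamma$ over generation $j$ is at most $C2^{-j}$. Call a child of radius $r'$ \emph{marked} if its parent satisfies $C_1\delta\ge(r'/4)^{N'}$. By \eqref{children}, the sum of $(r')^{\sigma+\gamma N'}$ over the marked members of generation $j$ is at most $C2^{-j}$.

A point $x\in\Gamma_N$ of the initial core lies in the cores of a chain $(z_j,r_j)$ of descendants. For $t$ as in \eqref{order}, choose $j$ with $r_{j+1}<4t\le r_j$. By \eqref{comp}, $C_1\delta(z_j,r_j)\ge t^{N'}$, so $(z_{j+1},r_{j+1})$ is marked. Thus $x$ lies in marked cores of infinitely many generations. The set of such points is $\cH^{\sigma+\gamma N'}$-null.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}
The set of points near which $\Gamma$ is not an analytic hypersurface is relatively closed. By (K1), $f>0$ on $\Gamma\setminus\cB_0(u)$, so (K3) applies there. Regular points do not belong to the set, by Lemma \ref{analytic}. Neither do the points of $\Gamma_*$ at which the gap function vanishes to infinite order, by Theorem \ref{ucp}. What remains is contained in $\cB_0(u)$, in the singular points with $\operatorname{rank}H_z\ge2$, and in the set of Proposition \ref{finite}. Each of these has dimension at most $n-2$. \qed

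\section{Branch points and free boundaries}\label{branch}

In this section the obstacle is smooth and uniformly convex, and $n$ may be even.

\subsection{Proof of Theorem \ref{main}(i)}
We work near $x_0\in\Gamma$, with small balls $B=B_r(z)$, and write $m_B=\sup_B|Du|$. By (K2) and \eqref{EL}, the maps $(u(z+r\,\cdot)-u(z))/(rm_B)$ subconverge in $C^1_{\rm loc}$ to nonconstant harmonic maps as $r\to0$. The critical set of such a map is $\cH^{n-1}$-null. By compactness there is $c>0$ such that, for every small $B$, the set $B\cap\{|Du|\le cm_B\}$ is covered by balls whose radii satisfy $\sum r_i^{n-1}\le\frac12r^{n-1}$. We claim that
\begin{equation}\label{good}
\cH^{n-1}(\Gamma\cap B\cap\{|Du|>cm_B\})\le Cr^{n-1}.
\end{equation}

Let $y$ belong to this set, so that $f(y)\ge c'm_B^2$. In $B_{2r}(y)$ we have $0\le\Delta w\le Cm_B^2$. Harnack's inequality gives $w\le Cm_B^2r^2$ in $B_r(y)$. The map $v=\Pi\circ u$ solves $\Delta v=\nabla^2\Pi_u(Du,Du)$, because $\nabla\Pi\,\nu=0$. Schauder estimates give $|D^2v|\le Cm_B/r$ in $B_r(y)$. Since $f$ is a quadratic form in $Dv$ with coefficients smooth in $u$, we get $|Df|\le Cm_B^2/r$. So the measure estimate in (K3) applies, after scaling, in a ball $B_{c''r}(y)$. A bounded number of such balls yields \eqref{good}.

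Now repeat the covering inside each of the balls of radius $r_i$, and so on. A point of $\Gamma$ with $Du\ne0$ belongs to one of the sets in \eqref{good} after finitely many steps, since $Du$ is continuous. Therefore $\cH^{n-1}(\Gamma\cap B\setminus\cB_0(u))\le Cr^{n-1}\sum_j2^{-j}$. The set $\cB_0(u)$ is $\cH^{n-1}$-null by (K2). \qed

\subsection{Proof of Theorem \ref{planar}}
Take $x_0=0$ and let $P$ be as in (K2). Since $w\ge0$, the homogeneous harmonic polynomial $\nu(u(0))\cdot P$ is nonnegative, hence zero. In the plane, each scalar component of $P$ has gradient of length proportional to $|x|^{k-1}$. Diagonalizing $\nabla^2\rho(u(0))$, and dividing $w$ and $f$ by a constant $a>0$, we get
\[
f=f_0+O(|x|^{2k-3/2}),\qquad f_0=2k^2|x|^{2k-2}.
\]
By Harnack's inequality, $w\le C|x|^{2k}$. The usual nondegeneracy estimate, applied away from the origin, reads as follows for small $r$ and $\xi$:
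\begin{equation}\label{nd}
r/4\le|x|\le2r,\quad w\le\xi^2r^{2k}\text{ in }B_{C\xi r}(x)\quad\Longrightarrow\quad w(x)=0.
\end{equation}

\emph{Step 1. Classification.} Put $w_r(x)=r^{-2k}w(rx)$ and consider the energy of Weiss \cite{W},
\[
W(r)=\int_{B_1}(|Dw_r|^2+2f_0w_r)-2k\int_{\partial B_1}w_r^2.
\]
Since $\partial_rw_r=0$ where $w_r=0$, integration by parts gives $W'(r)\ge2r\int_{\partial B_1}(\partial_rw_r)^2-Cr^{-1/2}$. So $W(0^+)$ exists, and every blow-up has the form $w_0=|x|^{2k}g(\phi)$, where $g\ge0$ is $C^1$ and
\[
g''+4k^2g=2k^2\chi_{\{g>0\}}.
\]
We have $g\not\equiv0$. Otherwise \eqref{nd} gives $w=0$ on a small circle, hence inside it, contradicting $0\in\Gamma$. Solving the equation on each component of $\{g>0\}$ gives (a) or (b). Moreover $W(0^+)=\int_{B_1}f_0w_0$, and $\int g$ equals $\pi$ in case (a) and $J\pi/(2k)$ in case (b). So all blow-ups are of the same type.

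\smallskip
\emph{Step 2. Uniqueness in case (a).} We follow Monneau \cite{Mon}. A blow-up $w_0$ of type (a) satisfies $\Delta w_0=f_0$ and $w_0\ge0$. Hence $(w_r-w_0)\Delta(w_r-w_0)\ge-Cr^{1/2}$ in $B_1$, and
\[
\frac d{dr}\int_{\partial B_1}(w_r-w_0)^2=\frac2r\Big(W(r)-W(0^+)+\int_{B_1}(w_r-w_0)\Delta(w_r-w_0)\Big)\ge-Cr^{-1/2}.
\]
So $\int_{\partial B_1}(w_r-w_0)^2$ has a limit as $r\to0$, and the limit is zero.

\smallskip
\emph{Step 3. Uniqueness in case (b).} We show that the contact set is almost star-shaped. Fix a small $\tau>0$. For small $r$, let $\tilde w\ge0$ solve $\Delta\tilde w=f_0\chi_{\{\tilde w>0\}}$ in $B_R$, $R=r^{1-2\tau}$, with $\tilde w=w$ on $\partial B_R$. By comparison, $|\tilde w-w|\le CR^{2k+1/2}$. If $\tau$ is small enough, this gives
\[
|\tilde w-w|\le r^{1/4}|x|^{2k}\qquad\text{in }\mathcal A=\{r^{1+2\tau}<|x|<R\}.
\]
Every blow-up vanishes on an arc of length at least $\pi/(2k^2)$. By the analogue of \eqref{nd} for $\tilde w$, every dyadic annulus in $\mathcal A$ contains a disc of comparable size on which $\tilde w=0$.

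In the local coordinate $\zeta=(x_1+ix_2)^k$, we have $\Delta_\zeta\tilde w=2\chi_{\{\tilde w>0\}}$ and $\tilde w\le C|\zeta|^2$. Let $\lambda$ be the negative part of the least eigenvalue of $D^2_\zeta\tilde w$ in $\{\tilde w>0\}$, extended by zero. It does not depend on the branch of the coordinate. By the $C^{1,1}$ estimate, $\lambda\le C$ in $\mathcal A$ outside its two extreme dyadic annuli. Pure second derivatives of $\tilde w$ are harmonic in $\{\tilde w>0\}$ and have nonnegative lower limit at the free boundary \cite{C98}. So $\lambda$ is subharmonic.

Because $\lambda$ vanishes on the discs found above, its supremum on a dyadic annulus is at most $1-c$ times its supremum on that annulus and its two neighbors. Iterating, we find $\lambda\le Cr^{c}$ for $r^{1+\tau}\le|x|\le r$. In this range, along each ray, the second derivative of $\tilde w$ with respect to $|\zeta|$ is therefore at least $-Cr^c$.

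Suppose that $w(re^{i\phi})=0$ for all $\phi$ in an arc $I$. On the corresponding rays, $\tilde w\le r^{2k+1/4}$ at $|x|=r$, and $\tilde w\le Cr^{2k(1+\tau)}$ at $|x|=r^{1+\tau}$. By the semiconvexity just proved, $w\le Cr^{2k+2\gamma}$ in between, for some $\gamma>0$. By \eqref{nd}, $w(\frac r2e^{i\phi})=0$ on the arc $I$ shortened by $Cr^\gamma$ at both ends. Iterating and summing the losses, we see that $w(2^{-j}re^{i\phi})=0$ for all $j\ge0$, on $I$ shortened by $C'r^\gamma$. Every blow-up vanishes on this shorter arc.

Now let the blow-up along $r_i\to0$ vanish on an open arc $I_0$, and let $I\Subset I_0$. By \eqref{nd}, $w(r_ie^{i\phi})=0$ on $I$ for large $i$. Letting $i\to\infty$, we see that every blow-up vanishes on $I$, and hence on $I_0$. So the interior of $\{g=0\}$ is the same for all blow-ups. It determines $g$ in case (b). \qed

\appendix
\section{Analyticity of the regular part}

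The following is an application of the method of Kinderlehrer, Nirenberg and Spruck \cite{KNS}.

\begin{lem}\label{analytic}
If $\partial M$ is analytic, then $\Gamma$ is analytic near each regular point at which $f>0$.
\end{lem}

\begin{proof}
Take the point to be $0$, with $f(0)=1$ and $e_n$ the normal pointing into $\{w>0\}$. Let $v$ denote $\Pi\circ u$ in an analytic chart of $\partial M$. Then $\Delta v=b(v,w,Dv,Dw)$ across $\Gamma$, and $f=f(v,w,Dv)$, with $b$ and $f$ analytic in their arguments. Hence $v\in C^{2,\alpha}$ and $f\in C^{1,\alpha}$. By \cite{KN}, $\Gamma$ is $C^{2,\alpha}$ and $w$ is $C^{3,\alpha}$ up to $\Gamma$ in $\{w>0\}$.

Put $y=(x',D_nw)$ and $Y(y)=x_ny_n-w$, so that $x_n=D_nY$. For $y_n\ge0$ define
\[
v^+(y)=v(y',D_nY),\qquad v^-(y)=v(y',D_nY-2y_n).
\]
The functions $Y\in C^{3,\alpha}$ and $v^\pm\in C^{2,\alpha}$ solve an analytic system. The boundary conditions on $\{y_n=0\}$ express $Y=0$ and the continuity of $v$ and $D_nv$. Give $Y$ weight $3$ and $v^\pm$ weight $2$. Give the equation for $w$ weight $-1$ and those for $v$ weight $0$. In the variables $V^\pm=\dot v^\pm-D_nv(0)D_n\dot Y$, the principal part of the linearization at $0$ is
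\begin{gather*}
\Delta V^\pm=0,\qquad\Delta\dot Y=\mathcal PV^+\qquad\text{in }\{y_n>0\},\\
V^+=V^-,\qquad D_nV^++D_nV^-=0,\qquad\dot Y=0\qquad\text{on }\{y_n=0\},
\end{gather*}
where $\mathcal P$ has order one. This system is triangular and elliptic. A decaying exponential solution has $V^\pm=0$ and then $\dot Y=0$, so the complementing condition holds. By Morrey's theorem \cite[Chapter 6]{Mo}, $Y$ is analytic up to $\{y_n=0\}$. Thus $\Gamma=\{x_n=D_nY(x',0)\}$ is analytic.
\end{proof}

\end{document}
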